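\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tC}{\widetilde{C}^{\circ}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Equations and cohomology of punctual Quot schemes for surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}
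\maketitle

\section*{Introduction.}

Let $s$ be a point of a smooth complex surface $S$, let $\m$ be its ideal,
and let $r,d\geq 1$. The quotients $\Oo_S^{\oplus r}\to A$ of length $d$
concentrated at $s$ form a reduced projective scheme
$Q=\mathrm{Quot}_{[s]}(r,d)$, the \emph{punctual Quot scheme}. Baranovsky
\cite{B1} and Ellingsrud and Lehn \cite{EL} proved that $Q$ is irreducible of
dimension $rd-1$; the case $r=1$ is due to Brian\c con and Iarrobino. In this
paper we determine the homogeneous coordinate ring of $Q$.

Each $A$ is a quotient of $W=(\Oo_S/\m^d)^{\oplus r}$, so $Q$ lies in the
Grassmannian of $d$-dimensional quotients of $W$. Let $\V$ be the tautological
quotient bundle and $\Oo(1)=\det\V$. The Pl\"ucker coordinates are the brackets
$[u_1,\dots,u_d]\in\Lambda^dW$. A function $f\in\m$ acts on $A$ with trace zero,
hence the linear forms
$$
\partial_f[u_1,\dots,u_d]=\sum_{i=1}^d\,[u_1,\dots,fu_i,\dots,u_d]
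$$
vanish on $Q$. Let $B$ be the quotient of $\Sym(\Lambda^dW)$ by these linear forms
and the Pl\"ucker quadrics.

For $a\in\mathbb Z^d$ let $p_r(a)$ be the number of $r\times d$ matrices of
non-negative integers whose column sums $c_i$ satisfy
$c_1+\dots+c_j\leq a_1+\dots+a_j$ for all $j$, with equality for $j=d$. We write
$\Sigma^\mu$ for the Schur functor of highest weight $\mu\in\mathbb Z^d$, and
$K_{\mu,a}$ for the multiplicity of the weight $a$ in $\Sigma^\mu\C^d$.

\medskip

\noindent\textbf{Main Theorem.} The following holds for all $r$ and $d$.

(i) $B$ is a Cohen--Macaulay domain of dimension $rd$. It is the homogeneous
coordinate ring of $Q$, and $B_k=H^0(Q,\Oo(k))$ for all $k\geq0$.

(ii) If $\mu_1\geq\dots\geq\mu_d>-r$, then $H^i(Q,\Sigma^\mu\V)=0$ for $i>0$ and
$$
\dim H^0(Q,\Sigma^\mu\V)=\sum_a K_{\mu,a}\,p_r(a).
$$
In particular $\dim B_k=p_r(k,\dots,k)$, and $Q$ has degree $d^{\,rd-2}$.

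(iii) $Q$ is the scheme-theoretic fiber of
$\mathrm{Quot}(\Oo_S^{\oplus r},d)\to\Sym^dS$ over $d\cdot s$. It is also the special
fiber of a flat projective family over $\C$ whose other fibers are smooth toric
varieties.

(iv) $Q$ is smooth exactly at the quotients with $\m^{d-1}A\neq0$. It is normal
if and only if $d\leq3$.

\medskip

We first resolve the structure sheaf of the nilpotent commuting variety by a
Koszul complex over the flag variety, and find the equations of that variety.
The equations give the presentation of $B$. The weights of the complex give the
vanishing of cohomology, and a deformation of the complex gives the toric family.

\medskip

\noindent\textbf{Remark.} By (iv), normality cannot be added to (i). The bound
$\mu_d>-r$ in (ii) is optimal for $r\geq2$, since we will see that
$H^{r-1}(Q,\Sym^r\V^*)\neq0$.

\medskip

For $r=1$, Haiman \cite{H1}, \cite{H2} proved that the fiber is reduced and
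Cohen--Macaulay, established the vanishing in (ii) and described the spaces of
sections. Its singularities were studied in \cite{Gr}, \cite{BS}. We know no
earlier source for the presentation in (i) or the toric family in (iii), even
when $r=1$. On a smooth \emph{curve} the punctual Quot scheme is an affine
Schubert variety, and the forms $\partial_f$ are surface analogues of the shuffle
equations of \cite{KLMW}, \cite{MWY}. The local structure of the nilpotent
commuting variety was studied by Ngo \cite{Ng} for $d=2$ and by Funck and
Shotton \cite{FS} for $d=3$.

Several ideas below are borrowed. The Koszul complex is that of Negu\c t's
flags of sheaves \cite{Ne}; see also Ma \cite{Ma}. Hodge theory was applied to
such complexes by Ginzburg \cite{Gi}, who proved that the ring called $\tR$
below is Cohen--Macaulay. The reducedness of the commuting scheme is a theorem of
Sempliner and Yang \cite{SY}. Both facts are reproved in the course of the
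argument. Lemma 2.3 uses Teleman's method \cite{T}, with a weight estimate of the
kind found in \cite{PT}. Our deformation is an additive version of the Steinberg
component considered in \cite{FS}.

\section{Nilpotent commuting variety.}

For $d=1$ we have $Q=\PP^{r-1}$ and the Main Theorem is clear, so let $d\geq2$. Put
$V=\C^d$, $G=GL(V)$, $\g=\mathrm{End}(V)$ and $R=\C[\g\times\g]$. Let $C$ be the variety
of commuting pairs $(X,Y)$, and let $N\subset C$ be the variety of nilpotent ones.
They are irreducible, of dimensions $d^2+d$ and $d^2-1$ (\cite{MT}, \cite{B2}). An
operator is \emph{regular} if it has a cyclic vector.

Let $\Fl$ be the variety of complete flags $F_1\subset\dots\subset F_d=V$, and put
$L_i=F_i/F_{i-1}$. Let $\bb$ be the bundle of operators preserving the flag, and
$\n\subset\bb$ the subbundle of nilpotent ones. Total spaces are denoted by the same
letters. Operators $X,Y\in\bb$ act on $L_i$ by scalars $x_i,y_i$.

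For $I\subset\Delta=\{1,\dots,d-1\}$ let $\bb_I\subset\bb$ be given by $x_k=x_{k+1}$ for
$k\in I$. Let $\n_I\subset\n$ be given by the vanishing of the induced maps
$L_{k+1}\to L_k$ for $k\in I$. Then $[\bb_I,\bb_I]\subset\n_I$.

If a bundle $E$ on a smooth variety $M$ is given with a section, $K(M,E)$ denotes
the Koszul complex, with $\Lambda^pE^*$ in degree $-p$. We will use the following
standard fact.

\smallskip
\noindent(K) \emph{If $E'\subset E$ is a subbundle and the induced section of $E/E'$
vanishes transversally along $M'$, then $K(M,E)\to K(M',E')$ is a
quasi-isomorphism.}
\smallskip

With the section $[Y,X]$, define
$$
\bA=R\Gamma K(\n\oplus\n,\n_\Delta),\quad
\bS_I=R\Gamma K(\n\oplus\bb_I,\n_I),\quad
\bR_I=R\Gamma K(\bb_I\oplus\bb_I,\n_I).
$$
These complexes are bounded, and their cohomology groups are finitely generated
graded $R$-modules.

\begin{theorem}
(a) $H^j\bA=0$ for $j\neq0$, and $R\to H^0\bA$ induces an isomorphism
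$\C[N]\simeq H^0\bA$. This ring is Cohen--Macaulay.

(b) The ideal of $N$ is generated by the entries of $[X,Y]$ and the functions
$\tr(X^aY^b)$, $a+b\geq1$.
\end{theorem}

Let $T$ be the total space of $\n$, and let $T_I\subset T$ be that of $\n_I$. The
divisors $D_k=T_{\{k\}}$ cross normally, and $\Oo(D_k)=L_kL_{k+1}^{-1}$. Put
$D_I=\sum_{k\in I}D_k$ and $D=D_\Delta$, so that $\Oo(-D)=L_1^{-1}L_d$. For a vector
bundle $L$ on $T$ set
$$
\HH^j_I(L)=\bigoplus_{q-p=j}H^q(T,\Omega^p_T(\log D_I)\otimes L).
$$

\begin{lemma}
(a) $H^q(T_I,\Omega^p_{T_I})=0$ for $q>p$ and all $I$.

(b) For $j>0$ one has $\HH^j_\Delta(\Oo(-D))=0$, and $\HH^j_I(\Oo)=0$ for all $I$.
\end{lemma}

We postpone the proof of this lemma to Section 3.

\bigskip

\noindent\emph{Proof of Theorem 1.1:}

\medskip

\emph{Step 1.} Let $\bA'=R\Gamma\big(K(\n\oplus\n,\n_\Delta)\otimes L_1^{-1}L_d\big)$. We show that
$\bA,\bA',\bS_I,\bR_I$ have no cohomology in positive degrees.

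For a smooth $G$-variety $M$, let $K_M$ be the Koszul complex on $M\times\g$ of the
section $(m,Y)\mapsto Y\cdot m$ of the tangent bundle $\Theta_M$. Define $K_T(I)$ in the
same way, using $\Theta_T(-\log D_I)$. Its term of degree $-p$ is the pull-back of
$\Omega_T^p(\log D_I)$.

The vertical vectors lying in $\n_I$ form a subbundle of $\Theta_T(-\log D_I)$. The
quotient is an extension of $\g/\bb$ by the trivial bundle spanned by the fields
$u_k\,\partial/\partial u_k$, $k\in I$, where $u_k$ is a fiberwise linear equation of
$D_k$. An element $Y\in\bb$ gives the vertical vector $[Y,X]$, whose class is
$\sum_{k\in I}(y_k-y_{k+1})u_k\,\partial/\partial u_k$. Thus the action identifies the
quotient with $\g/\bb_I$, and (K) gives
\begin{equation}
R\Gamma K_T(I)\simeq\bS_I ,
\end{equation}
compatibly with enlarging $I$ and with twisting by line bundles.

Since $\bb_\Delta=\n\oplus\C$, Lemma 1.2(b) proves the claim for $\bS_I$, $\bA$ and
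$\bA'$. The complex $\bS_I$ is obtained from $\bR_I$ by taking the Koszul complex of
the distinct functions among the $x_i$. By the graded Nakayama lemma the claim holds
for $\bR_I$, and
\begin{equation}
H^0\bS_I=H^0\bR_I/(x_1,\dots,x_d).
\end{equation}

\medskip

\emph{Step 2.} As $\omega_{\Fl}=\det\n$, the total spaces $\n\oplus\n$ and $\bb\oplus\bb$
both have canonical bundle $(\det\n)^{-1}$. Grothendieck duality and the
self-duality of Koszul complexes give
$$
\bA'\simeq R\Hom_R(\bA,R)[d^2+1],\qquad
\bR_\emptyset\simeq R\Hom_R(\bR_\emptyset,R)[d^2-d],
$$
and the same formula with $\bA$ and $\bA'$ interchanged. The complexes $\bA,\bA'$ are
supported on $N$, of codimension $d^2+1$, and $\bR_\emptyset$ is supported on $C$, of
codimension $d^2-d$. The groups $\Ext^j_R(-,R)$ vanish below the codimension of the
support. By Step 1 the right hand sides therefore have no cohomology in negative
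degrees. So all three complexes are modules. Each has only one non-zero
$\Ext^j_R(-,R)$, hence is Cohen--Macaulay.

Let $N^\circ\subset N$ be the open set where $X$ is regular. Over the regular
nilpotent orbit $T\to\g$ is an embedding. There $\mathrm{ad}\,X:\n\to\n_\Delta$ is onto,
since its kernel has dimension $d-1$. Hence $N^\circ$ is smooth and $H^0\bA$ restricts
to $\Oo_{N^\circ}$. Being Cohen--Macaulay, $H^0\bA$ embeds in $\Gamma(N^\circ,\Oo)$.

\medskip

\emph{Step 3.} We describe $\tR=H^0\bR_\emptyset$. Let $C^\circ\subset C$ be the open set
where some $aX+bY$ is regular. We claim that
\begin{equation}
\mathrm{codim}_C(C\setminus C^\circ)\geq3 .
\end{equation}
The pairs whose joint generalized eigenspaces have dimensions $m_1,\dots,m_l$ form a
set of codimension $\sum(m_i-1)$. Such a pair is outside $C^\circ$ only if, on one of
these spaces, no linear combination of the two nilpotent parts is regular. This is
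impossible for $m_i=1$. It adds $3$ to the codimension for $m_i=2$, and at least $1$
for $m_i\geq3$. This proves (3).

Let $\tC$ be the zero scheme of $[Y,X]$ in the part of $\bb\oplus\bb$ where some $aX+bY$
is regular. If $X$ is regular then $\mathrm{ad}\,X:\bb\to\n$ is onto, so the section is
transversal. Moreover $Y=h(X)$ for a unique polynomial $h$ of degree $<d$, and an
invariant flag amounts to an ordering of the eigenvalues. So this chart of $\tC$ is
$$
\Big\{(X,h,x_1,\dots,x_d):\ X\text{ regular},\ \det(z-X)=\prod(z-x_i)\Big\},
\qquad y_i=h(x_i).
$$
It is irreducible, and $(x_1,\dots,x_d)$ maps it smoothly to $\C^d$. The other charts
are obtained by linear changes of $X,Y$. Thus $\tC$ is smooth and irreducible, and
$\mathfrak S_d$ acts on it by permuting the pairs $(x_i,y_i)$. By Step 2 and (3),
$\tR=\Gamma(\tC,\Oo)$.

\medskip

\emph{Step 4.} Let $\mathfrak S_{d-1}$ be the stabilizer of $1$. We prove that
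\begin{equation}
R/([X,Y])\to\tR\ \text{ is injective},\qquad
R[x_1,y_1]\to\tR^{\,\mathfrak S_{d-1}}\ \text{ is onto}.
\end{equation}
Let $\p$ be the bundle on $\PP^{d-1}$ of operators preserving a line $F_1$. The smooth
$G$-varieties $\bb,\p,\g$ all have dimension $d^2$. Let $f:\bb\to M$ be the natural proper
map, where $M=\p$ or $\g$. For each of the three varieties the wedge product identifies
$K_M$ with $\mathcal{H}om(K_M,\omega_M[d^2])$. Hence the pull-back of forms
$f^*:K_M\to Rf_*K_\bb$ has a Grothendieck dual $\mathrm{Tr}:Rf_*K_\bb\to K_M$. Where $X$
has distinct eigenvalues, $f$ is finite \'etale and $\mathrm{Tr}$ is the sum over the
sheets.

Applying (K) to the vertical vectors gives $K_\bb\simeq K(\bb\oplus\bb,\bb)$ and
$K_\p\simeq K(\p\oplus\p,\p)$. The section of $\bb$ lies in $\n$, and $\bb/\n$ is trivial.
So the first complex is filtered by the complexes
$K(\bb\oplus\bb,\n)\otimes\Lambda^j\C^d[j]$, $j\geq 0$, and $H^0R\Gamma K_\bb=\tR$.

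For $M=\g$, the map $\mathrm{Tr}\circ f^*$ is an $R$-linear endomorphism of $R/([X,Y])$.
It is multiplication by an element equal to $d!$ on a dense subset of $C$, hence by a
unit. This proves the injectivity.

For $M=\p$, the map $(X,x_1)\mapsto(X-x_1)|_{F_1}$ gives an exact sequence
$$
0\to V^*\otimes\Oo(-1)\to(\g\oplus\C)^*\otimes\Oo\to\p^*\to0
$$
on $\PP^{d-1}$. Its tensor powers resolve $(\p^*)^{\otimes m}$, with a sum of copies of
$\Oo(-e)$ in position $e$. Hence $(\p^*)^{\otimes m}$ has no higher cohomology, and all its
sections come from $((\g\oplus\C)^*)^{\otimes m}$. It follows that the terms of
$K(\p\oplus\p,\p)$ are acyclic and that $H^0R\Gamma K_\p$ is a quotient of $R[x_1,y_1]$.
If $\phi\in\tR$ is $\mathfrak S_{d-1}$-invariant, then $f^*\mathrm{Tr}\,\phi=(d-1)!\,\phi$,
because this holds on a dense open subset of $\tC$. This proves (4).

\medskip

\emph{Step 5.} Fix $k\in\Delta$, and put $\xi=x_k-x_{k+1}$, $\eta=y_k-y_{k+1}$. Let
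$\tR^\pm$ be the eigenspaces of the transposition $(k,k+1)$. We show that
\emph{a function $\phi\in\tR^+$ which vanishes at all points of $\tC$ with $\xi=\eta=0$
lies in $\xi\tR^-+\eta\tR^-$}. Consider
$$
0\to\tR^+\xrightarrow{(-\eta,\xi)}\tR^-\oplus\tR^-\xrightarrow{(\xi,\eta)}\tR^+\to H\to0,
$$
where $H$ is the cokernel. On the chart where $aX+bY$ is regular, $a\xi+b\eta$ generates
the ideal $(\xi,\eta)$. It defines a smooth divisor, fixed pointwise by the
transposition. If $\xi\alpha+\eta\beta=0$ with $\alpha,\beta\in\tR^-$, then
$$
\beta/\xi=-\alpha/\eta=(a\beta-b\alpha)/(a\xi+b\eta)
$$
is therefore regular on every chart. So the sequence is exact.

The modules $\tR^\pm$ are Cohen--Macaulay of dimension $\dim C$. Hence the associated
primes of $H$ have codimension at most $2$ in $C$. On each chart $\phi$ is
$a\xi+b\eta$ times an anti-invariant function, so its class in $H$ vanishes over
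$C^\circ$. By (3) this class is zero.

\medskip

\emph{Step 6.} Filter $K_T(\Delta)$ by the number $m$ of logarithmic poles. The part
$m=0$ is $K_T(\emptyset)$. The $m$-th quotient has the terms
$\bigoplus_{|J|=m}\Omega^{p-m}_{T_J}$, so by Lemma 1.2(a) its hypercohomology lies in
degrees $\leq-m$. The first quotient is $\bigoplus_kK_T(\{k\})/K_T(\emptyset)$. By (1) and
the long exact sequences, $H^0\bS_\emptyset$ maps onto $H^0\bS_\Delta$ and onto each
$H^0\bS_{\{k\}}$, and the kernel of the first map is the sum of the kernels of the others.

By (2) and Nakayama's lemma, $\tR\to H^0\bR_{\{k\}}$ is onto. Call its kernel
$\mathfrak j_k$, and let $\mathfrak a\subset\tR$ be the ideal generated by all $x_i,y_i$.
Since $H^0\bS_\Delta=(H^0\bA)[y_1]$, we obtain
$$
H^0\bA=\tR\big/(\mathfrak a+\mathfrak j_1+\dots+\mathfrak j_{d-1}).
$$

Let $\phi^\natural$ denote the average of $\phi\in\tR$ over $\mathfrak S_d$. We have
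$(x_1^ay_1^b)^\natural=\frac1d\tr(X^aY^b)$. Averaging first over $\mathfrak S_{d-1}$ and using
(4), we see that $\phi^\natural$ comes from $R$. We also see that $(x_1\phi)^\natural$ and
$(y_1\phi)^\natural$ come from the ideal $\mathfrak t\subset R$ generated by the traces in
(b). By symmetry, all of $\mathfrak a^\natural$ comes from $\mathfrak t$.

A point of $N^\circ$ has a single preimage in $\tC$, so $\phi$ and $\phi^\natural$ agree there.
By Step 2 they have the same image in $H^0\bA$. Thus $R\to H^0\bA$ is onto, and (a)
follows.

Finally, let $g\in R$ vanish on $N$. Its image in $\tR$ is invariant and lies in
$\mathfrak a+\sum\mathfrak j_k$. Evaluation at a point with $x_k=x_{k+1}$ and $y_k=y_{k+1}$
factors through $H^0\bR_{\{k\}}$. Hence Step 5, applied to the sum of an element of
$\mathfrak j_k$ and its transpose, gives $\mathfrak j_k^\natural\subset\mathfrak a^\natural$. So
the image of $g$ comes from $\mathfrak t$, and (4) gives $g\in\mathfrak t+([X,Y])$. \qed

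\section{Proof of the Main Theorem.}

The plan is to identify $B$, and then the ring of sections of $Q$, with the ring of
$SL(V)$-invariant functions on $N\times V^{\oplus r}$. Choose local coordinates $x,y$ at
$s$. Put $\VV=\g^{\oplus2}\times V^{\oplus r}$. Let $\VV_b$ be the set of
$(X,Y,v_1,\dots,v_r)$ for which the smallest subspace $V'$ containing the $v_i$ and
stable under $X,Y$ has codimension $b$. The open set $\VV_0$ is the stable, and also
the semistable, locus for the determinant character. It is a principal $G$-bundle over
its quotient (cf. \cite{K}). Put $U=(N\times V^{\oplus r})\cap\VV_0$.

\begin{lemma}
The fiber of $\mathrm{Quot}(\Oo_S^{\oplus r},d)\to\Sym^dS$ over $d\cdot s$ is reduced, and
$U\to Q$ is the frame bundle of $\V$. Hence $Q$ is integral and Cohen--Macaulay of
dimension $rd-1$.
\end{lemma}

\begin{proof}
We may take $S$ affine. The ideal of $d\cdot s$ is generated by the power sums
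$\sum_if(s_i)$, $f\in\m$, so the fiber is defined by the equations $\tr(f|\V)=0$. By the
Cayley--Hamilton theorem these force $f^d$ to act by zero. As $\m^d$ is spanned by $d$-th
powers, $\V$ is a family of $\C[x,y]/\m^d$-modules over the fiber. Its frame bundle is
therefore the subscheme of $\VV_0$ given by the equations of Theorem 1.1(b), which is $U$.
\end{proof}

\begin{lemma}
The natural map $B\to\C[N\times V^{\oplus r}]^{SL(V)}$ is an isomorphism.
\end{lemma}

\begin{proof}
We construct its inverse, treating relations in the manner of \cite{P}. Take any
finite list of matrix variables and vector variables. Let $\mathcal F$ be the polynomial
ring on two kinds of symbols: traces $\tr(w)$ of non-empty words in the matrices, taken up
to rotation, and alternating brackets $[u_1,\dots,u_d]$, where each $u_i$ is a word
(possibly empty) applied to a vector variable. By the first fundamental theorem,
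$\mathcal F$ maps onto the ring of $SL(V)$-invariants. Let $\mathcal J\subset\mathcal F$ be
generated by the traces, the Pl\"ucker relations and all $\partial_w[u_1,\dots,u_d]$ with
$w$ non-empty. We claim that \emph{every relation among the invariants lies in
$\mathcal J$}.

By polarization, it is enough to treat a relation multilinear in $m$ matrices $Z_j$
and $kd$ vectors. The case $k=0$ is clear, so let $k\geq1$. Write $Z_j=z_j\otimes\phi_j$,
with a vector $z_j$ and a covector $\phi_j$. Let $E$ be the vector space whose basis
consists of the $z_j$ and the $kd$ vector variables. A multilinear monomial of
$\mathcal F$ is the same as a distribution of this basis among $k$ brackets and the
arguments of $\phi_1,\dots,\phi_m$. So our relations form the multilinear part of the
kernel of
$$
\Sym^k(\Lambda^dE)\otimes E^{\otimes m}\to H^0(\mathrm{Gr},\mathcal Q^{\otimes m}(k)).
$$
Here $0\to\mathcal K\to E\otimes\Oo\to\mathcal Q\to0$ is the tautological sequence on the
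Grassmannian of $d$-dimensional quotients of $E$.

By Bott's theorem, $\Sigma^\nu\mathcal K\otimes\Oo(k)$ can have higher cohomology only in a
degree $ed$, where $e\geq1$ and $\nu_e\geq k+d+e$. Then $|\nu|\geq ed+2$. Therefore
$H^{j-1}(\mathcal K^{\otimes j}(k))=0$ for $j\geq2$. The resolution
$(\mathcal K\to E\otimes\Oo)^{\otimes m}$ of $\mathcal Q^{\otimes m}$ now shows that, modulo
Pl\"ucker relations, the kernel is spanned by $m$ copies of
$H^0(\mathcal K(k))\otimes E^{\otimes(m-1)}$. The $GL(E)$-module $H^0(\mathcal K(k))$ is
irreducible or zero, so it is spanned by multiples of $H^0(\mathcal K(1))=\Lambda^{d+1}E$.
It remains to consider multilinear monomial multiples of
$$
\sum_{i=0}^d(-1)^i[e_0,\dots,\widehat{e_i},\dots,e_d]\,\phi_j(e_i),
$$
where the $e_i$ are basis vectors of $E$.

To rewrite such an element in $\mathcal F$, follow the symbol $z_j$. If it is the
argument of another $\phi_{j'}$, pass to $z_{j'}$, and continue. This produces a non-empty
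word $w=\cdots Z_{j'}Z_j$. The chain ends either at one of the $e_i$, say $e_0$, or in
another bracket. Accordingly we get a multiple of one of
\begin{gather*}
\tr(w)[u_1,\dots,u_d]-\partial_w[u_1,\dots,u_d],\\
\sum_{i=0}^d(-1)^i[u_0,\dots,\widehat{u_i},\dots,u_d]\,[wu_i,u_2',\dots,u_d'].
\end{gather*}
The first lies in $\mathcal J$. In the second, the elements
$\partial_w[u_i,u'_2,\dots,u'_d]$ allow us to move $w$ to the $u'_l$, which leaves a sum of
Pl\"ucker relations. The claim is proved.

Now take the variables $X,Y,v_1,\dots,v_r$. Map $\mathcal F$ to $B$ by sending the traces
to $0$, the matrices $X,Y$ to $x,y$, and the $v_i$ to the generators of $W$. By the claim,
this map descends to $\C[\VV]^{SL(V)}$. By Theorem 1.1(b) and complete reducibility, an
invariant vanishing on $N\times V^{\oplus r}$ is a sum of invariant multiples of traces
and of an element $g(X,Y,[X,Y],v)$, where $g$ is an invariant linear in a third matrix.
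All of these go to zero in $B$, as one sees by expanding $g$ in traces and brackets. This
gives the inverse.
\end{proof}

\begin{lemma}
If $\mu_d>-r$, then $H^i(Q,\Sigma^\mu\V)=0$ for $i>0$, and
$$H^0(Q,\Sigma^\mu\V)=(\C[N\times V^{\oplus r}]\otimes\Sigma^\mu V)^G.$$
Moreover $H^i(Q,\omega_Q(k))=0$ for $i>0$ and $k>0$.
\end{lemma}

\begin{proof}
Call a $G$-module $E$ \emph{admissible} if, for $1\leq b\leq d$, any $b$ coordinates of
any of its weights have sum greater than $-b(d-b)-rb$. We first show that in this case
\begin{equation}
R\Gamma(\VV,E\otimes\Oo)^G\simeq R\Gamma(\VV_0,E\otimes\Oo)^G .
\end{equation}
Let $b\geq1$. Fix a decomposition $V=V'\oplus V''$ with $\dim V''=b$. Let $P$ be the
stabilizer of $V'$, with nilradical $\mathfrak u=\Hom(V'',V')$. Let $M\subset\VV_b$ be the
locus where the generated subspace is $V'$. At a point of $M$ the map
$$
\Hom(V',V/V')\to\Hom(V',V/V')^{\oplus2}\oplus(V/V')^{\oplus r},\quad
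h\mapsto([h,X],[h,Y],hv_i),
$$
is injective. Hence $\VV_b=G\times^PM$ is smooth. Its normal bundle $\mathcal N$ is the
cokernel of this map, of rank $b(d-b)+rb$.

The local cohomology sheaf of $E\otimes\Oo$ along $\VV_b$ is filtered by the bundles
$\mathcal E_j=E\otimes\det\mathcal N\otimes\Sym^j\mathcal N$. The $G$-invariant cohomology of
$\mathcal E_j$ is computed from the invariants of $GL(V')\times GL(V'')$ in
$\Lambda^\bullet\mathfrak u^*\otimes H^\bullet(M,\mathcal E_j)$. Let $\C^*$ act with weight $0$
on $V'$ and weight $1$ on $V''$. It has weight $1$ on $\mathcal N$ and on $\mathfrak u^*$, and
$M$ is the product of its fixed locus with $\mathfrak u^{\oplus2}$. By admissibility all
weights of $\C^*$ on the above space are positive, so there are no invariants. Removing
$\VV_d,\dots,\VV_1$ in turn proves (5).

Next we bound the weights in the minimal free resolution of $\C[N]$ over $R$. We have
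$(\g/\n)^*=\bb$. So by Theorem 1.1(a), each irreducible constituent of
$\mathrm{Tor}^R(\C[N],\C)$ occurs in the cohomology of
$\Lambda^\bullet(\bb\oplus\bb\oplus\n_\Delta^*)$ on $\Fl$. The weights of this bundle have
the form $\chi=\sum m_\beta\beta$, where $\beta$ runs over the weights of $\n$ and
$-1\leq m_\beta\leq2$. With $\rho=-\frac12\sum\beta$, the coefficients of $\chi+\rho$ are at
most $\frac32$ in absolute value. Hence any $b$ coordinates of $\chi+\rho$ have sum at
most $\frac32b(d-b)$.

The $b$ largest coordinates of $\rho$ have sum $\frac12b(d-b)$. By Bott's theorem, any $b$
coordinates of a weight of $\mathrm{Tor}^R(\C[N],\C)$ thus have sum at most $b(d-b)$. All
$d$ coordinates add up to zero, so this sum is also at least $-b(d-b)$. The same bounds
hold for the dual resolution, which resolves $\omega_N$.

All coordinates of the weights of $\Sigma^\mu V$ exceed $-r$. After tensoring with
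$\Sigma^\mu V$, both resolutions therefore have admissible terms. So (5) holds for
$\Oo_N\otimes\Sigma^\mu V$ and $\omega_N\otimes\Sigma^\mu V$, pulled back to $\VV$. The lemma
follows, because $\VV$ is affine and $\omega_Q(k)$ pulls back to
$\omega_N\otimes(\det V)^{k-r}$ on $U$.
\end{proof}

\begin{lemma}
There is a $G$-stable closed cone $\mathbf N\subset\g^{\oplus2}\times\C$, flat over $\C$,
with fiber $N$ over $0$. Its fiber over $t\neq0$ is the smooth variety of pairs such that
$Y$ has eigenvalues $t,2t,\dots,dt$ and $[X,Y]=tX$.
\end{lemma}

\begin{proof}
Consider the bundle over $\Fl$ of triples $(X,Y,t)$ with $X\in\n$, $Y\in\bb$ and
$y_k=kt$ for all $k$. On its total space $[Y,X]+tX$ is a section of $\n_\Delta$. Let $H^j$
be the hypercohomology groups of the Koszul complex. They are finitely generated graded
$R[t]$-modules, and the cone of multiplication by $t$ on the complex computes $\bA$. By
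Theorem 1.1(a) and Nakayama's lemma, $H^j=0$ for $j\neq0$, the sequence
$0\to H^0\xrightarrow{t}H^0\to\C[N]\to0$ is exact, and $H^0$ is a quotient of $R[t]$. Put
$\mathbf N=\mathrm{Spec}\,H^0$.

For $t\neq0$ the eigenlines of $Y$ determine the flag and split it. The section
multiplies the entry $X_{ij}$ by $(i-j+1)t$. So it is transversal, and its zero scheme is
as stated.
\end{proof}

\begin{lemma}
A point $(X,Y)\in N$ is smooth if and only if $\m^{d-1}V\neq0$.
\end{lemma}

\begin{proof}
The condition says that some $aX+bY$ is regular. Such points are smooth, since $N^\circ$
is smooth. They form a dense set, stable under the group
$\Gamma=G\times\mathrm{Aut}(\C[x,y]/\m^d)$, which acts on $N$.

By Theorem 1.1(b), the ideal of $N$ in $\mathfrak{sl}(V)^{\oplus2}$ is generated by the
functions $\tr(Z[X,Y])$, $Z\in\g$, and $\tr f(X,Y)$, $f\in\m^2$. The symplectic form
$\tr(X_1Y_2-X_2Y_1)$ identifies their differentials, up to sign, with the vectors
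$([Z,X],[Z,Y])$ and $(f_y(X,Y),-f_x(X,Y))$. These are tangent to the $\Gamma$-orbit. At a
smooth point they span a space of dimension $2(d^2-1)-\dim N=\dim N$. The orbit is then
open, so it meets the dense set above and lies in it.
\end{proof}

\bigskip

\noindent\emph{Proof of the Main Theorem:}

\medskip

(i) Lemmas 2.2 and 2.3 give $B=\bigoplus_{k\geq0}H^0(Q,\Oo(k))$. So $B$ is a domain of
dimension $rd$. Being generated by $\Lambda^dW$, it is the homogeneous coordinate ring of
$Q$. Let $0<i<\dim Q$. Then $H^i(Q,\Oo(k))=0$ for $k\geq0$ by Lemma 2.3, and for $k<0$ by
the same lemma and Serre duality on the Cohen--Macaulay variety $Q$. Hence $B$ is
Cohen--Macaulay.

\smallskip

(iii) The first assertion is Lemma 2.1. For the second, take the quotient by $G$ of the
stable locus in $\mathbf N\times V^{\oplus r}$. It is flat over $\C$, with special fiber $Q$.
It is projective over $\mathrm{Spec}\,\C[\mathbf N]^G$, and $\C[\mathbf N]^G=\C[t]$ because
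$\C[N]^G=\C$.

For $t\neq0$ diagonalize $Y$, with eigenlines $L_1,\dots,L_d$. The remaining data are maps
$\xi_k:L_{k+1}\to L_k$ and $v^{(k)}:\C^r\to L_k$, taken modulo the diagonal torus.
Stability means that $v^{(d)}\neq0$ and $(v^{(k)},\xi_k)\neq0$ for $k<d$. So the fiber is a
smooth toric variety, a tower of $d-1$ bundles with fiber $\PP^r$ over $\PP^{r-1}$.

On this fiber $\Sym^r\V^*$ has the direct summand $L_d^{-r}$, the pull-back of
$\omega_{\PP^{r-1}}$. By semicontinuity $H^{r-1}(Q,\Sym^r\V^*)\neq0$, as stated in the
Introduction.

\smallskip

(ii) The vanishing is in Lemma 2.3. The graded $\C[t]$-module
$(\C[\mathbf N\times V^{\oplus r}]\otimes\Sigma^\mu V)^G$ is free, and its fiber at $0$ is
$H^0(Q,\Sigma^\mu\V)$. Its fiber at $1$ is the space of torus invariants in
$\C[\xi,v]\otimes\Sigma^\mu V$. A monomial of degree $e_k$ in $\xi_k$ and $c_k$ in $v^{(k)}$
cancels the weight $a$ exactly when $c_k+e_k-e_{k-1}=a_k$ for all $k$, where $e_0=e_d=0$.
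There are $p_r(a)$ such monomials, which gives the formula.

The number $p_r(k,\dots,k)$ counts the lattice points of $k\Pi$, where $\Pi$ is a polytope
in the simplex of non-negative real $r\times d$ matrices with total sum $d$. This simplex
has normalized volume $d^{\,rd-1}$. A general point of it is moved into $\Pi$ by exactly
one cyclic rotation of the columns: one must start after the index $j$ at which
$c_1+\dots+c_j-j$ is largest. Hence $\deg Q=d^{\,rd-2}$.

\smallskip

(iv) The smooth locus is given by Lemmas 2.1 and 2.5. As $Q$ is Cohen--Macaulay, it is
normal if and only if $U$ is smooth in codimension one. For $d=2$ the only singular point
of the threefold $N$ is $0$. For $d=3$ a singular pair has $\m^2V=0$, so both operators
factor through maps $V/V'\to V'$ for some line or plane $V'$. Such pairs form a set of
dimension at most $6$, whereas $\dim N=8$.

Let $d\geq4$. If $X$ has Jordan type $(d-1,1)$, the nilpotent elements of its centralizer
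form a linear subspace of codimension $2$. So the pairs with such an $X$ form an
irreducible set of codimension one in $N$. It contains the cyclic module
$\C[x,y]/(x^{d-1},xy,y^2)$, hence gives a set of codimension one in $U$. At a smooth point,
$X$ is a polynomial in a regular nilpotent operator, so the sizes of its Jordan blocks
differ by at most one. Our set is therefore singular, and $Q$ is not normal. \qed

\section{Proof of Lemma 1.2.}

For a vector bundle $L$ on a smooth variety $M$ put
$$
\tau(M,L)=\sup\{q-p:\ H^q(M,\Omega^p_M\otimes L)\neq0\}.
$$

\emph{Step 1.} We use the following form of Saito's vanishing theorem.

\smallskip
\noindent\emph{Let $M$ be smooth of dimension $n$, and let $f:M\to\C^a\times\PP^b$ be a
projective morphism with $\dim M\times_fM\leq n$. Then
$H^q(M,\Omega_M^p\otimes f^*\Oo(1))=0$ for $p+q>n$.}
\smallskip

Indeed, $f$ is semismall, so $Rf_*\mathbb Q[n]$ underlies a single Hodge module. The graded
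pieces of its de Rham complex are the complexes $Rf_*\Omega^p_M[n-p]$ \cite{S1}. Extend the
Hodge module to $\PP^a\times\PP^b$. By \cite[2.33]{S2}, the graded pieces twisted by
$\Oo(k,1)$, $k>0$, have no hypercohomology in positive degrees. Now take the direct limit
over $k$.

Let $Z$ be the cotangent bundle of a partial flag variety of $V$, with its projective map
to $\g$. Recall that $\dim Z\times_\g Z=\dim Z$. Let $E_1,E_2$ be globally generated bundles
on $Z$. Let $Z'=\PP(E_1)\times_Z\PP(E_2)$ parametrize their rank one quotients, and put
$e=\dim Z'-\dim Z$. We claim that
\begin{equation}
\tau(Z',\Oo(1,1))\leq e .
\end{equation}
The bundles $\Omega^j(1)$, $j>0$, on a projective space are acyclic. This gives Le Potier's
isomorphism
$$H^q(Z',\Omega^p_{Z'}(1,1))=H^q(Z,\Omega^p_Z\otimes E_1\otimes E_2).$$
Sections of $\Oo(1,1)$ define a map $f:Z'\to\g\times\PP^b$ which is injective on the fibers
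of $Z'\to Z$. Hence $\dim Z'\times_fZ'\leq\dim Z+e$, and the groups above vanish for
$p+q>\dim Z+e$. The symplectic form gives $\Omega^p_Z\simeq\Omega_Z^{\dim Z-p}$, which turns
this range into $q-p>e$.

\medskip

\emph{Step 2.} We prove that, for $J\subset\Delta$,
\begin{equation}
\tau(T_J,\Oo)\leq0,\qquad\tau(T_J,L_1^{-1})\leq|J|,\qquad
\tau(T_J,L_1^{-1}L_d)\leq|J|\ \text{ if }J\neq\Delta .
\end{equation}
The first inequality is part (a) of the lemma.

We need three facts about a map $f:M'\to M$ of smooth varieties and a bundle $L$ on $M$.
If $f$ is a projective bundle, then $R^if_*\Omega^p$ is $\Omega_M^{p-i}$ or zero, so
$\tau(M',L)\leq\tau(M,L)$. If $f$ is the blow-up of a smooth center $M_0$, then
$f_*\Omega^p=\Omega^p_M$, and $R^if_*\Omega^p$ is $\Omega^{p-i}_{M_0}$ or zero for $i>0$
\cite[Ch. IV]{Gs}. So $\tau(M',L)\leq\max(\tau(M,L),\tau(M_0,L))$. If $f$ is proper and
birational, duality splits $\Omega^p_M\to Rf_*\Omega^p_{M'}$, so $\tau(M,L)\leq\tau(M',L)$.

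For $P\subset\Delta$, let $k^-$ and $k^+$ denote the neighbors of $k$ in $P\cup\{0,d\}$. For
$J\subset P$, let $Z(P,J)$ consist of a partial flag $(F_k)_{k\in P}$ and an operator $X$
such that
$$
XF_k\subset F_{k^-}\quad(k\in P\cup\{d\}),\qquad XF_{k^+}\subset F_{k^-}\quad(k\in J).
$$
This is a vector bundle over the partial flag variety. We have $Z(\Delta,J)=T_J$, and
$Z(P,\emptyset)$ is a cotangent bundle. Let $k\in J$ with $k^+\notin J$, and let $L$ be a
bundle not involving $F_k$. We forget $F_k$ in two situations.

\smallskip

(A) \emph{Suppose $k^-=k-1\notin J$.} Then $Z(P,J)$ is a projective bundle over
$Z(P\setminus k,J\setminus k)$, so a bound on $\tau$ for the latter holds for the former.

\smallskip

(B) \emph{Suppose $k-1\in J$ and $k-2\in P\cup\{0\}$.} Put
$$M=Z(P\setminus k,\,J\setminus\{k-1,k\}),\qquad M_0=Z(P\setminus k,\,J\setminus k).$$
On $M$ the operator $X$ induces a map $F_{k^+}/F_{k-1}\to L_{k-1}$, which vanishes
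transversally along $M_0$. The variety $Z(P,J)$ parametrizes the lines in its kernel. On
the blow-up of $M$ along $M_0$, the kernel extends to a subbundle of corank one. The
projectivization of this subbundle maps properly and birationally to $Z(P,J)$. By the three
facts,
$$\tau(Z(P,J),L)\leq\max(\tau(M,L),\tau(M_0,L)).$$

Start with $T_J$ and divide $J$ into maximal runs of consecutive integers. Apply (B)
repeatedly to the largest element of a run, until at most its smallest element is left.
Remove that element by (A). Indices outside the original $J$ are never forgotten, so the
runs do not interact. For $L=\Oo$ we treat all runs in this way and reach cotangent
bundles. Then (6) with $E_1=E_2=\Oo$ gives the first inequality.

For $L=L_1^{-1}$ we do the same, but never apply (A) to $k=1$. The varieties reached
parametrize lines $F_1$ in the first member $F$ of the flag on a cotangent bundle (possibly
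$F=F_1$). Here $\mathrm{rk}\,F-1$ is at most the length of the run containing $1$, or zero
if there is no such run. Apply (6) with $E_1=F^*$ and $E_2=\Oo$.

For $L=L_1^{-1}L_d$ and $J\neq\Delta$, no run contains both $1$ and $d-1$. We treat the run
containing $d-1$ from its other end, applying the same operations to $V^*$ and keeping
$F_{d-1}$. Then (6) applies with $E_1=F^*$ and with $E_2$ the last quotient of the flag.
The number $e$ is at most the total length of these two runs. This proves (7).

\medskip

\emph{Step 3.} The sheaf $\Omega^p_T(\log D_I)$ is filtered by the sheaves
$\Omega_{T_J}^{p-|J|}$, $J\subset I$. Hence (7) gives $\HH^j_I(L)=0$ for $j>0$ in the
following cases:
\begin{equation}
L=\Oo\text{ or }L=L_1^{-1},\ \text{ any }I;\qquad\quad L=\Oo(-D),\ \ I\neq\Delta .
\end{equation}
Only the case $L=\Oo(-D)$, $I=\Delta$ remains.

Let $k\in I$ and $I'=I\setminus k$. The residue and restriction sequences are
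\begin{gather*}
0\to\Omega^p_T(\log D_{I'})\to\Omega^p_T(\log D_I)\to\Omega^{p-1}_{D_k}(\log D_{I'})\to0,\\
0\to\Omega^{p-1}_T(\log D_I)(-D_k)\to\Omega^{p-1}_T(\log D_{I'})\to
\Omega^{p-1}_{D_k}(\log D_{I'})\to0 .
\end{gather*}
They show that, for any $L$,
\begin{equation}
\HH^j_I(L)\simeq\HH^{j+2}_I(L(-D_k))\quad\text{if }\HH^i_{I'}(L)=0\text{ for all }i\geq j .
\end{equation}
The list (8) is closed under shrinking $I$. So induction on $|J|$ gives, for all pairs
$(L,I)$ in (8) and all $J\subset I$,
\begin{equation}
\HH^j_I(L(-D_J))=0\quad\text{for }j>2|J| .
\end{equation}
Now apply (9) with $I=\Delta$, adding the elements of $J$ one at a time. Its hypothesis is
supplied by (10) for $L=\Oo(-D)$ and the set $\Delta\setminus k$. We obtain
\begin{equation}
\HH^j_\Delta(\Oo(-D))\simeq\HH_\Delta^{j+2|J|}(\Oo(-D-D_J))\quad\text{for }j>0,\ J\subset\Delta .
\end{equation}

\medskip

\emph{Step 4.} The last argument imitates the way Hecke operators raise the degree of
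the constant sheaf in geometric Langlands theory. Suppose that $\HH^m_\Delta(\Oo(-D))\neq0$
for some $m>0$, and take the largest such $m$. Put $L=L_1^{-1}(-D)$ and $j=m+2(d-1)$.
Consider the sequence
$$
0\to F_{d-1}\otimes L\to V\otimes L\to\Oo(-2D)\to0 .
$$
By (10), $\HH^j_\Delta(V\otimes L)=0$. The subbundle is filtered by the line bundles
$$L_i\otimes L=\Oo(-D-D_1-\dots-D_{i-1}),\qquad i<d.$$
By (11) and the maximality of $m$, it follows that $\HH_\Delta^{j+1}(F_{d-1}\otimes L)=0$.
Hence $\HH^j_\Delta(\Oo(-2D))=0$. But (11) with $J=\Delta$ identifies this group with
$\HH^m_\Delta(\Oo(-D))\neq0$. This contradiction proves part (b). \qed

\end{document}
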